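# Isoperimetry does not determine the Nash inequality on amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all previously computed examples, the $\ell^2$-isoperimetric profile of a finitely generated group (equivalently, its optimal Nash inequality) is the square of the $\ell^1$-profile, and this has been conjectured in general. We disprove the conjecture. Within a wide range, every pair of profiles allowed by Cheeger's inequalities is realized at all scales by an elementary amenable group. Hence neither the Følner function nor the return probability determines the other. We also determine exactly which power laws can relate the $\ell^p$-profiles of a group, give solvable counterexamples, and answer a question of Saloff-Coste and Zheng on random walks with low moments.

## 1. Introduction

Bendikov and Maheux [BM] proved that a Nash inequality for a generator $\mathcal L$ passes, up to constants, to $\mathcal L^\alpha$, with the rate raised to the power $\alpha$. This was extended to all Bernstein functions in [SW, GM]. These theorems take the Nash inequality for $\mathcal L$ as input. On a group, the standard source of that input is isoperimetry, through Cheeger's inequality. This paper asks whether that step can lose information.

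### The problem

A *marked group* is a group $G$ with a finite generating tuple $(s_i)$. For $1\le p<\infty$ and finitely supported $f\ne0$ put
$$\mathcal E_p(f)=\sum_{g,i}|f(gs_i)-f(g)|^p,\qquad R_p(f)=\frac{\mathcal E_p(f)}{\|f\|_p^p},\qquad \Lambda_p(v)=\inf_{|\operatorname{supp}f|\le v}R_p(f).$$
We write $\Lambda_{p,G}$ when the group needs naming. One may restrict to $f\ge 0$, and for $p=1$ to indicator functions. A change of marking changes $\Lambda_p$ by a bounded factor.

The symbols $\lesssim$ and $\asymp$ denote bounds up to multiplicative constants, which may depend on $p$, for large values of the variable. The weaker relation $\simeq$ also allows a constant rescaling of the variable.

The Følner function is $\operatorname{Fol}(n)=\min\{v:\Lambda_1(v)\le1/n\}$. The profile $\Lambda_2$ is, up to constants, the optimal rate in the Nash inequality [SZ, Lemma 2.1]. It governs the probability $\Phi(n)$ that simple random walk returns at time $2n$. In particular, by [C, CG] (see [SZ, §2.1]), for $\beta>0$,
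$$\Lambda_2(v)\gtrsim(\log v)^{-1/\beta}\ \Longrightarrow\ -\log\Phi(n)\gtrsim n^{\beta/(\beta+1)},\tag{1}$$
and the same holds with both inequalities reversed.

The profiles satisfy the Cheeger inequalities [SZ, §2.2]
$$\Lambda_p^{q/p}\lesssim\Lambda_q\lesssim\Lambda_p\qquad(1\le p\le q).\tag{2}$$

**Problem.** Does $\Lambda_2\simeq\Lambda_1^2$ hold for every finitely generated group?

Bendikov, Pittet and Sauer observe that it holds in all known examples [BPS, §1.3], and Hutchcroft poses it as [H, Problem 1.2]. The stronger conjecture that $\Lambda_p\simeq\Lambda_1^p$ for all $p$ is recorded in [CD, §1].

**Previous results.** The answer is positive for groups of polynomial growth, polycyclic groups, and many other solvable groups and wreath products (see [BPS, Table 1] and [E, T, SZ]). Hutchcroft [H] proved it for all groups with diffusive random walk. Brieussel and Zheng realized essentially arbitrary profiles, again with the conjectured relation. We will use their result.

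**Theorem BZ** ([BZ, Theorem 1.1]). *Let $a:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded, with $a(1)=1$ and $a(x)/x$ nonincreasing. There is a finitely generated elementary amenable group with $\Lambda_p(v)\asymp a(\log v)^{-p}$ for $1\le p\le2$.*

### New results

**Theorem A.** *Let $a,b:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded, with $a(1)=b(1)=1$ and with $a(x)/x$ and $b(x)/x^{1/4}$ nonincreasing. If $a\le b\le a^2$, there is a finitely generated elementary amenable group with*
$$\Lambda_1(v)\asymp\frac1{a(\log v)},\qquad\Lambda_2(v)\asymp\frac1{b(\log v)}.$$
*If $a=b$, the group can be taken 4-generated, residually finite and (locally finite)-by-$\mathbb Z^3$.*

By (2), the condition $a\le b\le a^2$ is necessary up to constants. Let $G_0$ be the group obtained for $a=b=x^{1/4}$. It compares with the lamplighter groups as follows.

| Group | $\log\operatorname{Fol}(n)$ | $-\log\Phi(n)$ |
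|---|---|---|
| $\mathbb Z/2\wr\mathbb Z^4$ | $n^4$ | $n^{2/3}$ |
| $G_0$ | $n^4$ | $n^{4/5}$ |
| $\mathbb Z/2\wr\mathbb Z^8$ | $n^8$ | $n^{4/5}$ |

**Corollary 1.** *Let $d\ge8$ be real. A finitely generated group with $\log\operatorname{Fol}(n)\asymp n^d$ and $-\log\Phi(n)\asymp n^\gamma$ exists if and only if*
$$\frac d{d+2}\le\gamma\le\frac d{d+1}.$$

For $0<\alpha<2$, Bendikov and Saloff-Coste [BS] introduced the invariant $\widetilde\Phi_\alpha(n)=\inf_\mu\mu^{*2n}(e)$. The infimum is over symmetric probability measures with $\sup_{s>0}s\,\mu\{g:(1+|g|)^\alpha>s\}\le2$.

On $\mathbb Z/2\wr\mathbb Z^8$ one has $-\log\widetilde\Phi_\alpha(n)\asymp n^{8/(8+\alpha)}$ [SZ, §1.3]. This is the rate that [BM] gives for the fractional Laplacian $\mathcal L^{\alpha/2}$. Saloff-Coste and Zheng ask whether $\Phi$ always determines $\widetilde\Phi_\alpha$ [SZ, §1.1]. It does not.

**Corollary 2.** *The groups $G_0$ and $\mathbb Z/2\wr\mathbb Z^8$ have equivalent return probabilities, but inequivalent $\widetilde\Phi_\alpha$ for every $\alpha\in(0,2)$.*

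The next theorem treats all $p$ at once. The conjecture predicted that only $\theta(p)=p$ occurs.

**Theorem B.** *For $\theta:[1,\infty)\to\mathbb R$ the following are equivalent.*

1. *Some infinite finitely generated amenable group has $\Lambda_p\asymp\Lambda_1^{\theta(p)}$ for every $p\ge1$.*
2. *$\theta(1)=1$, $\theta$ is nondecreasing, and $\theta(p)/p$ is nonincreasing.*

*The group can be taken elementary amenable, with $\Lambda_1(v)\asymp1/\log\log\log v$.*

**Theorem C.** *For every $\varepsilon\in(0,1)$ there are a finitely generated solvable group of derived length at most 3 and a sequence $v_s\to\infty$ such that $\Lambda_2(sv_s)\ge\Lambda_1(v_s)^{1+\varepsilon}>0$ for all large $s$. In particular $\Lambda_2\not\simeq\Lambda_1^2$.*

We do not settle the Problem for finitely presented groups, or for groups with exponential Follner-type growth $\operatorname{Fol}(n)\simeq e^n$.

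### Method

We use arbitrarily large finite groups with $N$ generators arranged in a cycle. Omitting any one generator leaves a subgroup of size at most $e^{O(N^2)}$. To obtain a bounded generating set, we let a cursor on a three-dimensional discrete torus with $N$ points select the generator.

Omitting one generator then gives a small set with boundary ratio about $1/N$. The conjecture would require smoothing this set into a function with Rayleigh quotient about $1/N^2$. We show that the spectral gap is of order $1/N$, using the fact that a point in dimension three has capacity bounded below. A diagonal product then places one such group at each scale.

The use of diagonal products follows [BZ]. Our finite groups, and the angle argument for their spectral gap, come from work on property (T) and high-dimensional expanders [DJ, EJ, KO]. Section 6 uses the separation of lamp generators from [BZ] and the link between codes and expansion from [ALW].

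## 2. Three general lemmas

By the triangle inequality,
$$\|f(\cdot\,y)-f\|_p\le|y|\,\mathcal E_p(f)^{1/p},\tag{3}$$
where $|y|$ is the word length. The definition of $\Lambda_p$ makes sense on any set with a right $G$-action.

**Lemma 1.** *If $G$ acts on the right on a nonempty set $X$, for example a quotient group, then $\Lambda_{p,G}\ge\Lambda_{p,X}$.*

*Proof.* Fix $o\in X$ and put $\tilde f(x)=(\sum_{og=x}|f(g)|^p)^{1/p}$. This preserves the $\ell^p$ norm and does not increase the size of the support. By the reverse triangle inequality it does not increase $\mathcal E_p$. ∎

Let $G_j$ be groups marked by tuples $(s_{j,i})_i$ of the same length. Their *diagonal product* is the subgroup of $\prod_jG_j$ generated and marked by the elements $(s_{j,i})_j$. Each $G_j$ is a quotient of it, and factors may be grouped freely. A finite direct product is a special case, after padding the markings with identity elements.

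**Lemma 2.** *If $G$ is the diagonal product of $G_1,\dots,G_r$ and $f_j\neq0$ is finitely supported on $G_j$, then*
$$\Lambda_{p,G}\Big(\prod_j|\operatorname{supp}f_j|\Big)^{1/p}\le\sum_jR_p(f_j)^{1/p}.$$

*Proof.* Let $G$ act on $\prod G_j$ by right multiplication, and let $f=\bigotimes f_j$. Changing one coordinate at a time and using Minkowski's inequality gives $R_p(f)^{1/p}\le\sum R_p(f_j)^{1/p}$. Both $\mathcal E_p(f)$ and $\|f\|_p^p$ are sums over the cosets $gG$. So the restriction of $f$ to some coset is nonzero and has ratio at most $R_p(f)$. ∎

**Lemma 3.** *Let $Q$ be a finite marked group with balls $B_r$, and let $\varphi:Q\to\mathbb R$ have mean $\bar\varphi$. Then for every $g\in Q$,*
$$|\varphi(g)-\bar\varphi|\le\Big(1+2\sum_r r|B_r|^{-1/p}\Big)\mathcal E_p(\varphi)^{1/p},$$
*where $r$ runs over the powers of two with $1\le r<\operatorname{diam}Q$.*

*Proof.* Let $J\ge0$ be least with $2^J\ge\operatorname{diam}Q$. Let $Y_j$ be independent and uniform on $B_{2^j}$, and put $Z_j=gY_0\cdots Y_j$. Then $Z_J$ is uniform on $Q$, and the law of $Z_j$ has atoms of mass at most $1/|B_{2^j}|$. Conditioning on $Y_{j+1}$ and using Jensen's inequality and (3) gives
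$$\mathbb E|\varphi(Z_{j+1})-\varphi(Z_j)|\le2^{j+1}|B_{2^j}|^{-1/p}\mathcal E_p(\varphi)^{1/p}.$$
Also $|\varphi(Z_0)-\varphi(g)|\le\mathcal E_p(\varphi)^{1/p}$. Sum these bounds. ∎

## 3. The finite groups $U(N,D)$

Let $N\ge4$ and $D\ge1$. Consider the algebra of upper triangular $\mathbb Z\times\mathbb Z$ matrices over $\mathbb F_5$ with $w_{i+N,j+N}=w_{i,j}$. Take its quotient by the ideal of matrices whose entries vanish for $j-i\le D$.

For $i\in\mathbb Z/N$, let $E_{i,k}$ have entry 1 at each position $(j,j+k)$ with $j\equiv i$, and 0 elsewhere. Then $E_{i,k}E_{j,l}$ equals $E_{i,k+l}$ if $j\equiv i+k$, and is zero otherwise. Put
$$x_i=1+E_{i,1},\qquad U=U(N,D)=\langle x_i:i\in\mathbb Z/N\rangle.$$
We have $x_i^c=1+cE_{i,1}$. Shifting matrix indices gives an automorphism $x_i\mapsto x_{i+1}$.

Write $UT_n$ for the group of $n\times n$ upper unitriangular matrices over $\mathbb F_5$, with its $n-1$ standard superdiagonal generators.

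**Lemma 4.**

(a) *$5^{ND/2}\le|U|\le5^{ND}$.*

(b) *Let $I\subsetneq\mathbb Z/N$ consist of maximal arcs of $l_1,\dots,l_r$ consecutive residues. There is a homomorphism $\prod_jUT_{l_j+1}\to U$ sending the standard generators of the $j$th factor, in order, to the $x_i$ with $i$ in the $j$th arc.*

*Proof.* (a) The upper bound counts matrices. Call $(i,k)$ *attained* if $U$ contains an element $1+E_{i,k}+(\text{terms on higher diagonals})$. If $(i,k)$ and $(i+k,l)$ are attained and $N\nmid k+l$, then taking a commutator shows that $(i,k+l)$ is attained.

By induction, $(i,k)$ is attained whenever $N\nmid k$: use $k=(k-1)+1$, or $k=(k-2)+2$ if $N\mid k-1$. So at least $D/2$ successive quotients of the filtration of $U$ by diagonals have order $5^N$.

(b) For an arc $\{i,\dots,i+l-1\}$, place $UT_{l+1}$ as a diagonal block on the indices $i,\dots,i+l$, and repeat with period $N$. All these blocks are disjoint because the arcs are maximal and $I$ is proper. ∎

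**Lemma 5.** *In a unitary representation of $U$, let $\Pi_i$ be the projection onto the orthogonal complement of the $x_i$-fixed vectors, and let $\Delta=\sum_i\Pi_i$. Then for every vector $\xi$,*
$$\sum_i\|\Pi_i\xi\|^2\le10\|\Delta\xi\|^2,\qquad\sum_{i,j}|\langle\Pi_i\xi,\Pi_j\xi\rangle|\le30\|\Delta\xi\|^2.$$

*Proof.* The elements $x_i,x_{i+1}$ generate a quotient of the Heisenberg group $UT_3$. Put $T=\Pi_i+\Pi_{i+1}$. In a one-dimensional representation of $UT_3$ we have $T\in\{0,1,2\}$.

The other irreducible representations act on $\mathbb C^{\mathbb F_5}$, one generator by a shift and the other by multiplication by a nontrivial character. The two fixed spaces are lines whose angle has cosine $5^{-1/2}$. So $T$ has eigenvalues $1\pm5^{-1/2}$ and $2$.

In all cases $T^2\ge(1-5^{-1/2})T$, that is,
$$\Pi_i\Pi_{i+1}+\Pi_{i+1}\Pi_i\ge-5^{-1/2}(\Pi_i+\Pi_{i+1}).$$
If $j-i\notin\{0,\pm1\}$, then $\Pi_i$ and $\Pi_j$ commute, so $\Pi_i\Pi_j\ge0$. Let $\Sigma$ be the sum of these products over all such ordered pairs. Then
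$$\Delta^2\ge(1-2/\sqrt5)\Delta+\Sigma\ge\tfrac1{10}\Delta+\Sigma.$$
The first sum in the lemma equals $\langle\Delta\xi,\xi\rangle$. The second is at most $3\langle\Delta\xi,\xi\rangle+\langle\Sigma\xi,\xi\rangle$. Both claims follow. ∎

## 4. Proof of Theorem A

### 4.1 A sharp spectral gap

For $m\ge2$ put $N=m^3$ and
$$M(m,D)=U(N,D)\rtimes\mathbb Z/N.$$
Mark this group by $u=x_0$ and the three elements $1,m,m^2$ of $\mathbb Z/N$. Right multiplication by $u$ sends $(w,i)$ to $(wx_i,i)$. The other generators add $1$, $m$ or $m^2$ to $i$.

**Proposition 6.** *There is an absolute constant $c>0$ such that $M=M(m,D)$ satisfies $\Lambda_{2,M}(|M|/2)\ge c/N$.*

*Proof.* Expansion in base $m$ shows that $\mathbb Z/N$, marked by $1,m,m^2$, has diameter at most $3m$, and that $|B_r|\ge(r/3)^3$ for $r\le3m$. So the constant in Lemma 3 for $p=2$ is at most an absolute constant $\kappa$.

For an edge $e=(i,t)$ with $t\in\{1,m,m^2\}$, write $\nabla_e\varphi=\varphi(i+t)-\varphi(i)$. By Lemma 3 and the Riesz representation theorem, there are real functions $\eta_i$ on the edges such that, for all $\varphi$,
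$$\varphi(i)-\bar\varphi=\sum_e\eta_i(e)\nabla_e\varphi,\qquad\|\eta_i\|_2\le\kappa.\tag{4}$$
This linear identity also holds for vector-valued $\varphi$.

Let $f:M\to\mathbb R$ have mean zero, and put $\mathcal E=\mathcal E_2(f)$. Regard $f$ as the function $i\mapsto f_i=f(\cdot,i)$, with values in the right regular representation $\rho$ on $\ell^2(U)$. Then
$$\mathcal E=\sum_i\|\rho(x_i)f_i-f_i\|^2+\sum_e\|\nabla_ef\|^2.$$
Nontrivial fifth roots of unity are at distance more than 1 from 1, so $\sum_i\|\Pi_if_i\|^2\le\mathcal E$.

The vector $\bar f=N^{-1}\sum_i f_i$ is orthogonal to the constants, which form $\ker\Delta$. So $\bar f=\Delta\xi$ for some real $\xi$. By (4),
$$\|\bar f\|^2=\sum_i\langle\Pi_i\xi,\bar f\rangle=\sum_i\langle\Pi_i\xi,\Pi_if_i\rangle-\sum_e\Big\langle\sum_i\eta_i(e)\Pi_i\xi,\ \nabla_ef\Big\rangle.$$
By Lemma 5 and Cauchy–Schwarz, the first sum on the right is at most $\sqrt{10\,\mathcal E}\,\|\bar f\|$. For the second, Lemma 5 gives
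$$\sum_e\Big\|\sum_i\eta_i(e)\Pi_i\xi\Big\|^2=\sum_{i,j}\langle\eta_i,\eta_j\rangle\langle\Pi_i\xi,\Pi_j\xi\rangle\le30\kappa^2\|\bar f\|^2.$$
Hence $\|\bar f\|\le(\sqrt{10}+\sqrt{30}\,\kappa)\sqrt{\mathcal E}$.

By (4) we also have $\|f_i-\bar f\|\le\kappa\sqrt{\mathcal E}$ for each $i$. Therefore $\|f\|_2^2\le CN\mathcal E$ with $C$ absolute. Finally, a function supported on at most half of $M$ keeps at least half of its squared norm when its mean is subtracted. ∎

### 4.2 The case $a=b$

The hypotheses make $b$ continuous. For $s\ge1$ put $m_s=2^s$ and $N_s=8^s$, and choose $y_s$ with $b(y_s)=N_s$. Since $b(x)/x^{1/4}$ is nonincreasing,
$$y_s\ge N_s^4,\qquad y_{s+1}\ge8^4y_s.$$
Put $D_s=\lceil2y_s/N_s\rceil$ and $M_s=M(m_s,D_s)$. By Lemma 4(a), $|M_s|\ge2e^{y_s}$ and $\log|M_s|\lesssim y_s$.

Let $G$ be the diagonal product of all the $M_s$. It is 4-generated and residually finite.

**Lower bound on $\Lambda_2$.** If $y_{s-1}<x\le y_s$, then Lemma 1 and Proposition 6 give
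$$\Lambda_{2,G}(e^x)\ge\frac c{N_s}\ge\frac c{8b(x)}.\tag{5}$$

**Upper bound on $\Lambda_1$.** Fix $t\ge1$ and put $n=8^t$. We choose test sets for three ranges of factors.

*Factors with $s\le t$.* Take all of $M_s$. These sets have no boundary, and $\sum_{s\le t}\log|M_s|\lesssim y_t$.

*Factors with $t<s\le3t$.* Here $m_s\le n$. Put $l_s=\min(N_s,n^2/m_s)$, a power of two dividing $N_s$. Take
$$F_s=K_s\times\mathbb Z/N_s,\qquad K_s=\langle x_i:\ l_s\nmid i\rangle.$$
A generator can move $(w,i)\in F_s$ out of $F_s$ only if it is $u$ and $l_s\mid i$. So $R_1(1_{F_s})\le2/l_s$. By Lemma 4(b), $|K_s|\le5^{N_sl_s}\le5^{m_s^2n^2}$. Summing over this range,
$$\sum_sR_1(1_{F_s})\le\sum_{s>t}\frac2{N_s}+\sum_{s\le3t}\frac{2m_s}{n^2}\le\frac6n,\qquad\sum_s\log|F_s|\lesssim n^2\sum_{s\le3t}m_s^2\lesssim n^4.$$

*Factors with $s>3t$.* Let $T$ be their diagonal product. For $h\in\mathbb Z^3$ put
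$$\chi_s(h)=h_1+m_sh_2+m_s^2h_3\pmod{N_s}.$$
A nonzero $h$ has $\chi_s(h)\ne0$ for all large $s$, so the three translation generators generate a copy of $\mathbb Z^3$ in $T$. The conjugate $u_h=huh^{-1}$ has coordinates $x_{\chi_s(h)}$, and
$$T=\langle u_h:h\in\mathbb Z^3\rangle\rtimes\mathbb Z^3.$$

Let $\Omega=\{0,\dots,n-1\}^3$ and $K=\langle u_h:h\in\Omega\rangle$. For every $s>3t$ we have $m_s\ge2n$. Hence $\chi_s(\Omega)$ consists of $n^2$ maximal arcs of length $n$, indexed by $(h_2,h_3)$ and each ordered by $h_1$.

This pattern does not depend on $s$. So the maps of Lemma 4(b) combine into a single homomorphism from $(UT_{n+1})^{n^2}$ onto $K$, and $\log|K|\lesssim n^4$.

Take $F=K\Omega$. Since $whu=wu_hh$, we have $Fu=F$. Thus $R_1(1_F)=6/n$ and $\log|F|\lesssim n^4$.

*Conclusion.* Since $n^4\le y_t$, Lemma 2 gives $\Lambda_{1,G}(e^{Cy_t})\le12/N_t$ for an absolute constant $C\ge1$. If $Cy_t\le x<Cy_{t+1}$, then $b(x)\le8C^{1/4}N_t$. Hence $\Lambda_{1,G}(e^x)\lesssim1/b(x)$. Together with (5) and $\Lambda_2\lesssim\Lambda_1$, this proves
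$$\Lambda_{1,G}(v)\asymp\Lambda_{2,G}(v)\asymp1/b(\log v).$$

The kernel of $G\to\mathbb Z^3$ is generated by the $u_h$. Any finite set of indices $h$ lies in a translate of one of the cubes $\Omega$. The corresponding $u_h$ then generate a finite group, because the image in $T$ is finite and only finitely many finite factors remain. So $G$ is (locally finite)-by-$\mathbb Z^3$, and in particular elementary amenable.

### 4.3 The general case

Let $G$ be the group just constructed from $b$, and let $G'$ be the group of Theorem BZ for $a$. By Lemmas 1 and 2,
$$\max(\Lambda_{p,G},\Lambda_{p,G'})(v)\le\Lambda_{p,G\times G'}(v)\lesssim(\Lambda_{p,G}+\Lambda_{p,G'})(\sqrt v).$$
We have $a(x/2)\ge a(x)/2$, and likewise for $b$. So for $p=1,2$,
$$\Lambda_{p,G\times G'}(e^x)\asymp\max\{b(x)^{-1},a(x)^{-p}\}.$$
Since $a\le b\le a^2$, this is $1/a(x)$ for $p=1$ and $1/b(x)$ for $p=2$. Theorem A is proved. ∎

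### 4.4 The corollaries

*Proof of Corollary 1.* The condition $\log\operatorname{Fol}(n)\asymp n^d$ is equivalent to $\Lambda_1(v)\asymp(\log v)^{-1/d}$. Necessity follows from (1) and (2). For sufficiency write $\gamma=\beta/(\beta+1)$, so that $4\le d/2\le\beta\le d$. Apply Theorem A with $a=x^{1/d}$ and $b=x^{1/\beta}$, and then (1). ∎

*Proof of Corollary 2.* Both groups have $-\log\Phi(n)\asymp n^{4/5}$. Choose $\sigma$ with $\alpha/2<\sigma<\min(\alpha,1)$. The measures $\mu$ defining $\widetilde\Phi_\alpha$ have uniformly bounded $\sigma$-moment.

For large $x$ choose $F\subset G_0$ with $|F|\le e^x$ and $R_1(1_F)\le Cx^{-1/4}$. By (3),
$$|Fg\setminus F|/|F|\le\min(1,C|g|x^{-1/4})\le(C|g|)^\sigma x^{-\sigma/4}.$$
Let $P$ be right convolution by $\mu$, and let $f=1_F/\sqrt{|F|}$. Then $\langle Pf,f\rangle\ge1-C'x^{-\sigma/4}$. Positivity of $P^{2n}$ and Jensen's inequality give
$$|F|\,\mu^{*2n}(e)=\operatorname{tr}(1_FP^{2n}1_F)\ge\langle P^{2n}f,f\rangle\ge(1-C'x^{-\sigma/4})^{2n}.$$
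Taking $x=n^{4/(4+\sigma)}$ shows that on $G_0$,
$$-\log\widetilde\Phi_\alpha(n)\lesssim n^{8/(8+2\sigma)}=o\big(n^{8/(8+\alpha)}\big).\qquad∎$$

## 5. Proof of Theorem B

In an infinite amenable group $0<\Lambda_1(v)\to0$, so condition 1 implies condition 2 by the Cheeger inequalities (2). For the converse we need a substitute for Lemma 5 that works for all $p$.

### 5.1 Vertex expansion

Let $S=\{x_i^c:i\in\mathbb Z/N,\ c\in\mathbb F_5\}\subset U(N,D)$. This set is symmetric and contains 1.

**Lemma 7.** *If $A\subset U(N,D)$ and $|A|\le2^{(D-1)/2}$, then $|AS|\ge2|A|$.*

*Proof.* Let $\deg w$ be the largest $j\le D$ with $w_{0,j}\ne0$. Right multiplication by $x_i^c$ adds $cw_{0,j}$ to $w_{0,j+1}$ for each $j\equiv i$. So it raises the degree by at most one.

Let $w\in S^{D-1}$, $j=\deg w$ and $c\ne0$. Then $w'=wx_j^c$ has degree $j+1$, and $c=w'_{0,j+1}/w'_{0,j}$. Thus $w'$ determines $(w,c)$. By left invariance, $|A'S|\ge4|A'|$ for every set $A'$ contained in some $gS^{D-1}$.

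Now pick $g\in A$, and let $j\ge0$ be least with
$$|A\cap gS^{2j+2}|\le2|A\cap gS^{2j}|.$$
Then $2^j\le|A|$, so $2j\le D-1$. Put $A_1=A\cap gS^{2j}$, delete $A\cap gS^{2j+2}$ from $A$, and repeat with the remainder until it is empty.

The resulting sets satisfy $\sum|A_i|\ge|A|/2$ and $|A_iS|\ge4|A_i|$. The sets $A_iS$ are pairwise disjoint, so $|AS|\ge2|A|$. ∎

### 5.2 The factors

Let $H=(\mathbb Z/2\wr\mathbb Z)\times\mathbb Z$, marked by the lamp generator, the shift, and the generator of the last factor. For $k\ge2$ and $m\ge1$ consider the quotient
$$Q=(\mathbb Z/2\wr\mathbb Z/k)\times\mathbb Z/m,\qquad N=|Q|=k2^km.$$
Every $\varphi:Q\to\mathbb R$ satisfies
$$(\max\varphi-\min\varphi)^p\le C_p(1+m^p/N)\,\mathcal E_p(\varphi).\tag{6}$$

For $p=1$ this follows from connectedness. For $p>1$ we use Lemma 3. If $r\le6k$, then $|B_r|\ge2^{\lfloor r/6\rfloor}$. The lamplighter factor has diameter at most $3k$. So if $6k<r<\operatorname{diam}Q\le3k+m$, then $r<2m$ and $|B_r|\ge(N/m)(r/2)$. The sum in Lemma 3 is therefore $O_p(1+mN^{-1/p})$, which gives (6).

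Fix any bijection $\iota:Q\to\mathbb Z/N$, and let $U=U(N,D)$. Let $Q$ and one further generator $u$ act on the right on $X=U\times Q$ by
$$(w,g)h=(w,gh),\qquad(w,g)u=(wx_{\iota(g)},g).$$
Let $L(k,m,D)$ be the permutation group they generate, with its four marked generators. The conjugate $u_h=huh^{-1}$ acts as the element $(x_{\iota(gh)})_{g\in Q}$ of $U^Q$. Consequently
$$|L(k,m,D)|\le N5^{N^2D}.\tag{7}$$

**Proposition 8.** *The group $L=L(k,m,D)$ satisfies $\Lambda_{p,L}(2^{(D-1)/2})\ge c_p/(N+m^p)$.*

*Proof.* By Lemma 1 it suffices to consider $f\ge0$ on $X$ with support of size at most $2^{(D-1)/2}$. For $w\in U$ put
$$\phi(w)=\min_gf(w,g),\qquad\omega(w)=\max_gf(w,g)-\phi(w),$$
$$\delta(w)=\max_{g,\ 0\le c\le4}|f((w,g)u^c)-f(w,g)|.$$
By (6), $\|\omega\|_p^p\le C_p(1+m^p/N)\mathcal E_p(f)$. By the triangle inequality, $\|\delta\|_p\le10\,\mathcal E_p(f)^{1/p}$.

Let $\phi^*(w)=\max_{s\in S}\phi(ws)$. Its level sets are $\{\phi^*>t\}=\{\phi>t\}S$, so Lemma 7 gives $\|\phi^*\|_p\ge2^{1/p}\|\phi\|_p$. On the other hand, taking $g=\iota^{-1}(i)$ gives
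$$\phi(wx_i^c)\le f((w,g)u^c)\le\phi(w)+\omega(w)+\delta(w).$$
Hence $(2^{1/p}-1)\|\phi\|_p\le\|\omega\|_p+\|\delta\|_p$. It follows that
$$\|f\|_p^p\le N\|\phi+\omega\|_p^p\le C'_p(N+m^p)\,\mathcal E_p(f).\qquad∎$$

**Lemma 9.** *Let $\Omega$ be a set of at most $n$ elements, $n\ge1$. Let $\chi_\lambda:\Omega\to\mathbb Z/N_\lambda$ be any family of non-surjective maps. Then the elements $(x_{\chi_\lambda(h)})_\lambda$, $h\in\Omega$, generate a subgroup of $\prod_\lambda U(N_\lambda,D_\lambda)$ of order at most $5^{(2n)^{n+2}}$.*

*Proof.* Apply Lemma 4(b) to $\chi_\lambda(\Omega)$. Since $\sum(l_j+1)\le2n$, the product $\prod UT_{l_j+1}$ embeds block-diagonally in $UT_{2n}$. So the group marked by $(x_{\chi_\lambda(h)})_{h\in\Omega}$ is a marked quotient of a subgroup of $UT_{2n}$ marked by an $\Omega$-tuple of standard generators.

There are at most $(2n)^n$ such tuples. Our group is a quotient of the diagonal product of the corresponding subgroups, each of order at most $5^{(2n)^2}$. ∎

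### 5.3 The group

Assume condition 2, so that $1\le\theta(q)\le q$. For integers $t\ge1$ put
$$v_t=\exp\exp\exp(2^t),\qquad J_t=\{\lfloor t\theta(q)\rfloor:1\le q\le t\}\subset[t,t^2].$$
For each $j\in J_t$ make the following choices.

- Among the $q\in[1,t]$ with $\lfloor t\theta(q)\rfloor=j$, choose $q=q(t,j)$ minimizing the integer $m=\lceil2^{t\theta(q)/q}\rceil$.
- Let $k\ge2$ be least with $N=k2^km\ge2^j$.
- Let $D$ be least with $2^{(D-1)/2}\ge v_t$.

We have $m\le2^{j+1}$, and increasing $k$ by one multiplies $N$ by at most 3. Hence $2^j\le N\le16\cdot2^j$.

Put $L_{t,j}=L(k,m,D)$. Let $G$ be the diagonal product of all the $L_{t,j}$ and of $H$, where $u$ is trivial in $H$. Fix $p\ge1$.

**Lower bound.** For $t\ge p$ take $j=\lfloor t\theta(p)\rfloor$. This factor has $N\le16\cdot2^{t\theta(p)}$. By minimality it also has $m\le2\cdot2^{t\theta(p)/p}$. Lemma 1 and Proposition 8 give
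$$\Lambda_{p,G}(v_t)\gtrsim2^{-t\theta(p)}.\tag{8}$$

**Upper bound.** Let $t$ be large. Let $T$ be the diagonal product of $H$ and all $L_{t',j}$ with $t'>t$, so that $T=\langle u_h:h\in H\rangle\rtimes H$. Put
$$r=\lfloor2^{t\theta(p)/p}\rfloor\le2^t,\qquad\zeta(y)=\max(0,\min(y,r+1-y)).$$

Write an element of $H$ as $(\nu,y,z)$, with lamp configuration $\nu$, cursor $y$ and last coordinate $z$. Define $\psi(\nu,y,z)=\zeta(y)\zeta(z)$ if $\operatorname{supp}\nu\subset[1,r]$, and $\psi=0$ otherwise. This function is invariant under the lamp generator, so
$$R_p(\psi)\lesssim r^{-p}\lesssim2^{-t\theta(p)}.$$
Its support $\Omega$ has $r^22^r\le e^{2r}$ elements.

We now shrink $\Omega$ so that it maps onto none of the quotients $Q$ belonging to factors with $t'>t$.

- If $q(t',j)<p$, then $m\ge2^{t'\theta(p)/p}>r$, because $\theta(q)/q$ is nonincreasing. So $\Omega\to Q$ is already non-surjective.
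- If $q(t',j)\ge p$, then $j>t'\theta(p)-1$, because $\theta$ is nondecreasing. Remove from $\Omega$ one fibre of $H\to Q$ that carries at most a fraction $1/N\le2^{-j}$ of $\|\psi\|_p^p$.

Let $\Omega'$ be what remains. The total fraction of $\|\psi\|_p^p$ removed is at most
$$\sum_{t'>t}\ \sum_{j>t'\theta(p)-1}2^{-j}\le4\cdot2^{-t\theta(p)}.$$

Let $K=\langle u_h:h\in\Omega'\rangle\le T$. For each factor and each $g\in Q$, the map $h\mapsto\iota(gh)$ is non-surjective on $\Omega'$. Lemma 9 therefore gives $|K|\,|\Omega|\le v_{t+3}$ for large $t$.

Define $f$ on $T$ by $f(wh)=1_K(w)\psi(h)$, for $w\in\langle u_h:h\in H\rangle$ and $h\in H$. The generators of $H$ contribute $R_p(\psi)$ to $R_p(f)$. Since $whu=wu_hh$, the generator $u$ contributes at most twice the fraction removed. So $R_p(f)\lesssim2^{-t\theta(p)}$.

There are at most $t^3$ factors with $t'\le t$. By (7), each has $\log|L_{t',j}|\le2^{O(t^2)}\log v_t$. So the product of their orders is at most $v_{t+1}$ for large $t$. Using constant functions on these factors, Lemma 2 gives
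$$\Lambda_{p,G}(v_{t+4})\lesssim2^{-t\theta(p)}.\tag{9}$$

By (8), (9) and monotonicity, $\Lambda_{p,G}(v)\asymp(\log\log\log v)^{-\theta(p)}$ for every $p\ge1$.

Finally, a finite subset of $H$ maps onto $Q$ for only finitely many factors. By Lemma 9, the kernel of $G\to H$ is locally finite. So $G$ is elementary amenable. ∎

## 6. Proof of Theorem C

Fix an integer $k>2/\varepsilon$ and put $d=k^2+2$. Constants in this section depend only on $k$.

Let $q$ be a large prime. Let $\mathcal P$ be the space of polynomials over $\mathbb F_q$ in $d$ variables of total degree at most $q/2$. Then $\dim\mathcal P\ge(q/2d)^d$. By the Schwartz–Zippel lemma, a nonzero member of $\mathcal P$ vanishes on at most half of $\mathbb F_q^d$.

The dual space $V=\mathcal P^*$ is therefore spanned by the evaluations $\mathrm{ev}_y$, and translations permute these. The metabelian group
$$\Gamma_q=V\rtimes\mathbb F_q^d$$
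has $\log|\Gamma_q|\gtrsim q^d$. It is generated by $\gamma_0=\mathrm{ev}_0$ and the unit translations $\gamma_1,\dots,\gamma_d$, each of order $q$.

Let $W_q=\Gamma_q\wr(\mathbb Z/q)^k$, a group of derived length at most 3. Mark it by the $k$ unit translations of the base and, for $0\le i\le d$, by $\gamma_i$ placed at the site $(i\lfloor q/(d+1)\rfloor,0,\dots,0)$.

**Spectral gap.** The following elements have word length $O(q)$: every base translation and, in the lamp group at any one site, every element of $\mathbb F_q^d$ and every multiple $c\,\mathrm{ev}_y$. By (3), each of them moves $f\in\ell^2(W_q)$ by $O(\delta)$ in the right regular representation, where $\delta=q\,\mathcal E_2(f)^{1/2}$.

Write $P_Y$ for averaging over a subgroup $Y$, and fix a site. The characters of $V$ correspond to polynomials $\phi\in\mathcal P$. On the character of $\phi\ne0$, the average of the operators $c\,\mathrm{ev}_y$ over all $(c,y)$ acts as the scalar $\Pr_y(\phi(y)=0)\le1/2$. Hence $\|f-P_Vf\|\lesssim\delta$.

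Since $P_{\Gamma_q}=P_VP_{\mathbb F_q^d}$, we also have $\|f-P_{\Gamma_q}f\|\lesssim\delta$. Write $P_h$ for this projection at the site $h$. These $q^k$ projections commute, so $1-\prod_hP_h\le\sum_h(1-P_h)$. Averaging also over the base gives
$$\|f-P_{W_q}f\|^2\lesssim q^k\delta^2=q^{k+2}\mathcal E_2(f).$$
Thus
$$\Lambda_{2,W_q}(|W_q|/2)\gtrsim q^{-k-2}.\tag{10}$$

**A small set with small boundary.** Let $A_q\subset W_q$ consist of the elements whose lamp at the origin is trivial. Each lamp generator changes that lamp for exactly one cursor position. So
$$|A_q|=|W_q|/|\Gamma_q|,\qquad R_1(1_{A_q})=2(d+1)q^{-k}.$$

**The limit group.** Let $W=\mathbb Z^{d+1}\wr\mathbb Z^k$ with its standard marking. Given $R$, for all large $q$ the groups $W_q$ and $W$ satisfy the same relations of length at most $R$. Indeed, such a word cannot wrap around the base, cannot apply two different $\gamma_i$ at the same site, and has all exponents smaller than $q$ in absolute value.

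Let $n=q^k$. Let $F_q\subset W$ consist of the elements whose cursor and lamp support lie in a fixed cube of side $n$, with lamp values in $\{0,\dots,n-1\}^{d+1}$. Then
$$R_1(1_{F_q})\lesssim q^{-k},\qquad\log|F_q|\lesssim q^{k^2}\log q=o(\log|\Gamma_q|).$$

**The group.** Choose primes $q_1<q_2<\cdots$ inductively, so large that:

- $2s\,|F_{q_s}|\prod_{r<s}|W_{q_r}|\le|\Gamma_{q_s}|$;
- for every $r<s$, the groups $W_{q_s}$ and $W$ have the same relations of length at most $2+2\max_{g\in F_{q_r}}|g|$.

Let $G$ be the diagonal product of the $W_{q_s}$. It is infinite and solvable of derived length at most 3. By the second condition, the diagonal product of the factors after the $s$th contains a copy of $F_{q_s}$ with the same boundary ratio. Put
$$v_s=|A_{q_s}|\,|F_{q_s}|\prod_{r<s}|W_{q_r}|.$$

Lemma 2 gives $\Lambda_{1,G}(v_s)\lesssim q_s^{-k}$. By the first condition $sv_s\le|W_{q_s}|/2$, so Lemma 1 and (10) give $\Lambda_{2,G}(sv_s)\gtrsim q_s^{-k-2}$. Since $k+2<k(1+\varepsilon)$, we obtain $\Lambda_{2,G}(sv_s)\ge\Lambda_{1,G}(v_s)^{1+\varepsilon}$ for all large $s$.

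As $0<\Lambda_1(v_s)\to0$, no inequality $\Lambda_2(Cv)\le C\Lambda_1(v)^2$ can hold for all large $v$. ∎

## References

[ALW] N. Alon, A. Lubotzky, A. Wigderson, *Semi-direct product in groups and zig-zag product in graphs: connections and applications*, FOCS 2001.

[BM] A. Bendikov, P. Maheux, *Nash type inequalities for fractional powers of non-negative self-adjoint operators*, Trans. Amer. Math. Soc. 359 (2007); arXiv:math/0403174.

[BPS] A. Bendikov, C. Pittet, R. Sauer, *Spectral distribution and $L^2$-isoperimetric profile of Laplace operators on groups*, Math. Ann. 354 (2012), 43–72; arXiv:0901.0271.

[BS] A. Bendikov, L. Saloff-Coste, *Random walks driven by low moment measures*, Ann. Probab. 40 (2012).

[BZ] J. Brieussel, T. Zheng, *Speed of random walks, isoperimetry and compression of finitely generated groups*, Ann. of Math. 193 (2021), 1–105.

[C] T. Coulhon, *Ultracontractivity and Nash type inequalities*, J. Funct. Anal. 141 (1996).

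[CD] C. Correia, V. Dumoncel, *Isoperimetric profiles of lamplighter-like groups*, arXiv:2506.13235.

[CG] T. Coulhon, A. Grigor'yan, *On-diagonal lower bounds for heat kernels and Markov chains*, Duke Math. J. 89 (1997).

[DJ] J. Dymara, T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[E] A. Erschler, *On isoperimetric profiles of finitely generated groups*, Geom. Dedicata 100 (2003).

[EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[GM] I. Gentil, P. Maheux, *Super-Poincaré and Nash-type inequalities for subordinated semigroups*, arXiv:1105.3095.

[H] T. Hutchcroft, *Small-ball estimates for random walks on groups*, arXiv:2406.17587.

[KO] T. Kaufman, I. Oppenheim, *Construction of new local spectral high dimensional expanders*, STOC 2018.

[SW] R. Schilling, J. Wang, *Functional inequalities and subordination: stability of Nash and Poincaré inequalities*, arXiv:1105.3082.

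[SZ] L. Saloff-Coste, T. Zheng, *Random walks and isoperimetric profiles under moment conditions*, Ann. Probab. 44 (2016); arXiv:1501.05929.

[T] R. Tessera, *Isoperimetric profile and random walks on locally compact solvable groups*, Rev. Mat. Iberoam. 29 (2013), 715–737.
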